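\documentclass[11pt,a4paper]{article}

\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{convention}[thm]{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Positive entropy and asymptotic ergodicity of the periodic Lorentz gas with soft scatterers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a particle moving in a planar lattice of radial potentials of small range $r$ is chaotic and ergodic on all but a fraction $o(1)$ of its energy surface. Apart from regularity, we assume only that the deflection angle has nonzero derivative at almost every impact parameter. The Lyapunov exponent per collision is $(2+o(1))\log(1/r)$, as for hard discs, and for smooth potentials the Kolmogorov--Sinai entropy obeys Krylov's law. The theorem covers smooth repulsive potentials and truncated Lennard-Jones potentials, which lie outside the scope of the invariant cone method. It can be read as the Boltzmann--Sinai ergodic hypothesis for two soft discs, up to a set of small measure.
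\end{abstract}

\section{Introduction}

Let $\Gamma\subset\R^2$ be a lattice of covolume one, and let
\[
H_r(q,p)=\tfrac12|p|^2+\sum_{\Delta\in\Gamma}U\bigl(|q-\Delta|/r\bigr),\qquad q\in\R^2/\Gamma,
\]
be the Hamiltonian of the periodic Lorentz gas with scatterers of radius $r$. It also describes the relative motion of two particles on a flat torus. Fix an energy $E>0$. We call $U$ \textbf{admissible} if it vanishes on $[1,\infty)$, its restriction to $(0,1]$ is $C^\infty$, the function $q\mapsto U(|q|)$ has $E$ as a regular value, and near $q=0$ this function is either smooth or larger than $E$. A particle that meets a scatterer with impact parameter $rb$, $|b|<1$, is turned through an angle $\chi(b)$ that does not depend on $r$.

Our main result, Theorem~\ref{thm:main} with Corollary~\ref{cor:flow}, is the following. \emph{Let $U$ be admissible and let $\chi'\ne0$ almost everywhere. As $r\to0$, a single ergodic component carries the fraction $1-o(1)$ of the Liouville measure on $\{H_r=E\}$, and its Lyapunov exponent per collision is}
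\begin{equation}\label{eq:intro1}
(2+o(1))\log(1/r).
\end{equation}
\emph{If $U$ is smooth across $1$, the Kolmogorov--Sinai entropy of the flow is}
\begin{equation}\label{eq:intro2}
(4+o(1))\sqrt{2E}\;r\log(1/r).
\end{equation}
The condition on $\chi$ holds whenever $U$ is nonzero and real-analytic on $(0,1)$ and $U'(1^-)<2E$ (Proposition~\ref{prop:analytic}). Examples are the smooth bump $\exp(-1/(1-s^2))$, the Weeks--Chandler--Andersen potential, and the Lennard-Jones potential with a shifted-force cutoff, at every positive regular energy. No small radius is excluded, and the potential is not perturbed.

Krylov \cite{Kr} traced the statistical behaviour of a gas to the instability of its collisions, and estimated the entropy per collision by the logarithm of the ratio of the mean free path to the molecular size. For two hard discs, ergodicity is a theorem of Sinai \cite{Si}, and \eqref{eq:intro1} was predicted by Friedman, Oono and Kubo \cite{FOK} and proved by Chernov \cite{Ch}. Extending this theory from hard walls to realistic forces is an old problem. Kubo \cite{Ku} treated repelling potentials whose force jumps at the rim, and Knauf \cite{Kn} attracting Coulomb potentials. Donnay and Liverani \cite{DL} found general criteria and built special smooth potentials that are ergodic at a given energy; see also B\'alint and T\'oth \cite{BT}. All these proofs rest on an invariant cone field. A scatterer acts on a narrow beam as a lens of power proportional to $\chi'(b)$, and cones survive diverging lenses and strongly converging ones. They do not survive weakly converging lenses. These occur near the rim of a smooth repulsive potential, and near a rainbow, where $\chi'$ changes sign. The obstruction is real: softening can create elliptic islands, as shown by Baldwin \cite{Ba}, Donnay \cite{Do96,Do99}, and Turaev and Rom-Kedar \cite{TR}. Thus ergodicity fails in general, and the remaining question is whether a chaotic sea of positive, or nearly full, measure survives. We know of no earlier answer for a prescribed potential with weakly converging lenses. The kinetic limit of Marklof and Str\"ombergsson \cite{MS} allows general radial potentials, but it describes a bounded number of collisions. Our theorem answers the question for planar periodic gases of low density with finite-range forces.

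We use several techniques from the recent proof by OpenAI \cite{OA} that the standard map has positive entropy, and from its quantitative version by Slijep\v cevi\'c \cite{Sl}. From \cite{OA} come the mean shortfall, the truncation of Gromov products, the reduction to a cancellation estimate and a bridge estimate, and the use of nested covers at matched hyperbolic times. From \cite{Sl} comes the device of a quadratic inequality at a fixed parameter, closed by a bootstrap. The theorems of these papers concern the standard map, and their cancellation estimate depends on the form of the cosine, so we prove everything we need. The new ingredients are a cancellation estimate that does not depend on the scattering law, a bridge estimate for a map with many discontinuities, a short proof of the quadratic inequality without a corrector, and the construction of the large ergodic component.

\subsection{Structure of the argument}

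A typical collision expands by about $K=r^{-2}$. Let $g(i,j)$ be the logarithm, to base $K$, of the norm of the derivative between collisions $i$ and $j$. The \textbf{shortfall} $h(i,j)$ is $1-g(i,j)/(j-i)$ plus a penalty for irregular flights, and $e_n$ is the mean of $h(0,n)$. For fixed $n$ it is easy to see that $e_n\to0$ as $r\to0$. We must make this uniform in $n$.

The first input says that two adjacent stretches of $n$ collisions, each of nearly full growth, undo one another with probability at most $Ce^{-cn}$. Along a line in phase space, such a cancellation forces, at many scales, a relation
\begin{equation}\label{eq:intro3}
P\approx\frac1{\tau}+\frac{\kappa}{\tau^*},\qquad 0<\kappa\le1.
\end{equation}
Here $P$ is a quadratic polynomial in the position on the line, and $\tau,\tau^*$ are two rescaled free paths, one in the future and one in the past. Reversibility makes the two terms have the same sign. If $P$ is bounded, \eqref{eq:intro3} forbids short flights; if $P$ is large, it requires them. Either way a fixed proportion of the line is excluded. The deflection law does not appear in \eqref{eq:intro3}.

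The second input says that events at the two ends of a stretch of nearly full growth are independent up to a constant factor. Shadows cast by other scatterers cut the stable and unstable curves. We therefore work at \textbf{junctions}, collisions between two flights that are too short to be shadowed.

The two inputs imply, for powers of two $N\ge n_0^2$ and as long as $e_N$ is small,
\begin{equation}\label{eq:intro4}
e_N\le C\bigl(e_N^2+e_{n_0^2}+1/n_0\bigr).
\end{equation}
The reason is that a fast stretch with a loss of growth on each side has probability of order $e_N^2$, even after summation over all scales. Where this configuration is absent, the loss is confined to one short interval, and it cannot spread without a cancellation.

\subsection{Structure of the paper}

Section~\ref{sec:flights} sets up the collision map and the shortfall. Section~\ref{sec:curves} studies the image of a line at a hyperbolic time. Sections~\ref{sec:cancel} and~\ref{sec:bridge} prove the two inputs, and Section~\ref{sec:scales} proves \eqref{eq:intro4}. Section~\ref{sec:final} constructs the ergodic component and proves the main results. Appendix~\ref{sec:app} verifies the hypotheses on $\chi$ for potentials.

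\section{Flights, weights and the mean shortfall}\label{sec:flights}

We introduce charts in which time reversal is an isometry, attach a weight to each collision, and show that the mean shortfall over a fixed number of collisions tends to zero.

\begin{convention}
The deflection $\chi\colon(-1,1)\to\R/2\pi\Z$ is an odd function, defined almost everywhere, with two properties.
\begin{enumerate}
\item[(H1)] There is a function $\Lambda\ge1$ with $\int\log\Lambda\,db<\infty$ such that, for almost every $b$, $\chi$ is smooth within distance $1/\Lambda(b)$ of $b$, and its derivatives of orders $1$ to $4$ are bounded there by $\Lambda(b)$.
\item[(H2)] $\chi'\ne0$ almost everywhere.
\end{enumerate}
Every admissible potential satisfies (H1), by Proposition~\ref{prop:H1}. The radius $r$ is small and $K=r^{-2}$. Positive constants $c,C$ may depend on $\Gamma$, $\chi$ and constants fixed earlier, but not on $r$, the orbit or the times. The symbol $o(1)$ refers to $r\to0$ and is uniform in the orbit and the times. We write $\wedge$ for the determinant of two plane vectors.
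\end{convention}

For $u\in\R/2\pi K\Z$ put $\omega_u=(\cos(u/K),\sin(u/K))$, and let $(u,b)$ denote the directed line $\{q:\omega_u\wedge q=rb\}$. Its impact parameter relative to $\Delta\in\Gamma$ is
\[
b'=b+\varphi_\Delta(u),\qquad \varphi_\Delta(u)=r^{-1}\Delta\wedge\omega_u .
\]
Put $t_\Delta=r|\Delta|$ and $u_\Delta=K\arg\Delta$. Then $|\varphi_\Delta^{(k)}|\le t_\Delta K^{1-k}$.

\begin{definition}
A \textbf{flight} is a line $(u,b)$ with $|b|<1$, regarded as leaving the scatterer at $0$. Let $X_\Delta$ be the open set of flights that next enter the scatterer at $\Delta$ and touch no other on the way, and let $X=\bigcup X_\Delta$. The \textbf{rescaled length} of a flight in $X_\Delta$ is $\tau=\varphi_\Delta'(u)=r\Delta\cdot\omega_u=(1+o(1))t_\Delta$. The \textbf{collision map} and the \textbf{reversal} are
\[
T(u,b)=(u+K\chi(b'),\,b'),\qquad J(u,b)=(u+\pi K,\,-b').
\]
\end{definition}

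Both maps preserve the probability measure $\mu=du\,db/(4\pi K)$, to which $\PP$ and $\EE$ refer, and $JTJ=T^{-1}$. On $X_\Delta$ we use the chart $(u,y)$ with $y=(b+b')/2$. \emph{Norms, distances and straight lines in $X$ refer to these charts.} In them $T$ has determinant one, and $J(u,y)=(u+\pi K,-y)$ is an isometry that reverses orientation. We write $x_j=T^jx$, and $u_j,b_j,\tau_j,\Delta_j$ for the data of $x_j$. Thus $b_{j+1}=b'(x_j)$.

Only primitive vectors $\Delta$ occur, and $|u-u_\Delta|\le3/t_\Delta$ on $X_\Delta$. Lattice points off the line through a primitive $\Delta$ are at distance at least $1/|\Delta|$ from it. Hence there are no shadows for small $t_\Delta$:
\begin{equation}\label{eq:square}
\text{if $\Delta$ is primitive and $t_\Delta\le\tfrac14$, then $(b,b')$ maps $X_\Delta$ onto $(-1,1)^2$.}
\end{equation}
We measure the distance of a direction from resonance by the $1$-Lipschitz function
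\[
d(u)=\min\bigl\{|\Delta|\,|\Delta\wedge\omega_u|:\ \Delta\in\Gamma,\ 0<|\Delta|\le1/r\bigr\}.
\]
Summation over $\Delta$ gives
\begin{equation}\label{eq:dio}
\PP(d<\eta)\le C\eta\log K .
\end{equation}

\begin{definition}
The \textbf{regularity radius} $\rho(x)$ of $x\in X_\Delta$ is the supremum of the $\rho\le\frac12$ such that the disc $B(x,\rho)$ lies in $X_\Delta$ and the following hold at each of its points: $\rho\le\tau\le1/\rho$; $d(u)\ge\rho$; and $\chi$ is smooth near $b$ and $b'$, with derivatives of orders $1$ to $4$ at these two points bounded by $1/\rho$.
\end{definition}

The function $\rho$ is $J$-invariant and $1$-Lipschitz on each chart. Put $\rho_j=\rho(x_j)$. Let $f_j$ be the map $T$ on $B(x_j,\rho_j)$, with its values written in the coordinates $(u,y)$ attached to $\Delta_{j+1}$, whether or not they lie in $X_{\Delta_{j+1}}$. Explicitly,
\[
f_j(u,y)=\bigl(u^+,\ b'+\tfrac12\varphi_{\Delta_{j+1}}(u^+)\bigr),\qquad b'=y+\tfrac12\varphi_{\Delta_j}(u),\quad u^+=u+K\chi(b').
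\]
By the chain rule there is an absolute constant $A\ge1$ such that the \textbf{weights} $w_j=A\log_K\bigl(1/(\rho_j\rho_{j+1})\bigr)$ satisfy
\begin{equation}\label{eq:der}
\|D^kf_j\|\le K^{1+w_j}\quad\text{on }B(x_j,\rho_j),\quad1\le k\le4;\qquad \rho_j,\rho_{j+1}\ge K^{-w_j}.
\end{equation}

\begin{definition}
For integers $i\le j$ put $g(i,j)=g(j,i)=\log_K\|DT^{j-i}(x_i)\|$ and
\[
W(i,j)=\sum_{i\le l<j}w_l,\qquad \ell(i,j)=j-i+2W(i,j),\qquad D(i,j)=\ell(i,j)-g(i,j).
\]
We call $D$ the \textbf{deficit}, $h(i,j)=D(i,j)/(j-i)$ the \textbf{shortfall}, and $e_n=\EE h(0,n)$ the \textbf{mean shortfall}. For $I=[i,j]$ we also write $D(I)$, $h(I)$ and so on. The \textbf{Gromov product} is $(i|k)_j=\frac12\bigl(g(i,j)+g(j,k)-g(i,k)\bigr)$.
\end{definition}

\begin{lemma}\label{lem:D}
\begin{enumerate}
\item[(i)] $W\le D\le\ell$ and $|g(i,j)-(j-i)|\le D(i,j)$.
\item[(ii)] For $i\le j\le k$, $D(i,k)=D(i,j)+D(j,k)+2(i|k)_j$. So $D$ is superadditive and increases with the interval, and $e_n\le e_{2n}$. Adjoining an adjacent interval $I$ increases $D$ by at most $2\ell(I)$.
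\item[(iii)] If $p$ lies in the interval $I$ with endpoints $j$ and $k$, then $(p|k)_j\ge|p-j|-D(I)$.
\item[(iv)] $(i|k)_j\ge\min\{(i|p)_j,(p|k)_j\}-1$ for all $i,j,k,p$.
\end{enumerate}
\end{lemma}

\begin{proof}
A matrix in $\mathrm{SL}(2,\R)$ displaces the base point of the hyperbolic plane by twice the logarithm of its norm. So $2g\log K$ is the distance along a sequence of points of that plane. This gives the triangle inequality, and (iv) is Gromov hyperbolicity \cite{GH}. Items (i) and (ii) follow from the triangle inequality and $0\le g(i,j)\le j-i+W(i,j)$. For (iii), substitute $g=\ell-D$: each of $g(j,p)$ and $g(j,k)-g(p,k)$ is at least $|p-j|-D(I)$.
\end{proof}

\begin{lemma}\label{lem:start}
As $r\to0$, $\EE w_0\to0$, and $e_n\to0$ for every fixed $n$.
\end{lemma}

\begin{proof}
Let $R\ge2$, and consider four conditions on a flight:
\begin{enumerate}
\item[(a)] $1/R\le\tau\le R$;
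\item[(b)] $d(u)\ge1/R$;
\item[(c)] $\Lambda(b),\Lambda(b')\le R$;
\item[(d)] $|b+\varphi_{\Delta}(u)|$ differs from $1$ by at least $R^{-2}$ for all $\Delta\in\Gamma$ with $t_{\Delta}\le3R$.
\end{enumerate}
A displacement of size $cR^{-3}$ changes $b$, $b'$ and the quantities in (d) by less than $R^{-2}$. So the four conditions imply $\rho\ge cR^{-3}$.

The free segments sweep out disjoint parts of the unit tangent bundle of the torus, which gives $\EE\tau\le C$. For $\Delta\ne0$ we have $\PP(|\varphi_\Delta|\le3)\le Cr/|\Delta|$, and $\sum_{0<|\Delta|\le M}1/|\Delta|\le CM$. Hence (a) and (d) each fail with probability at most $C/R$. With \eqref{eq:dio},
\[
\PP(\rho<cR^{-3})\le CR^{-1}\log K+2\,\PP(\Lambda(b)>R).
\]
By (H1), $\EE\log(1/\rho)\le C\log\log K$, and so $\EE w_0\to0$.

Now suppose that $\tau_j$ and $|\chi'(b_j)|$ lie in $[1/R,R]$ for $0\le j\le n$. By (H2) the probability of this tends to one as $R\to\infty$, uniformly in $r$. Tangent vectors evolve by
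\[
db_{j+1}=db_j+\tau_j\,du_j,\qquad du_{j+1}=du_j+K\chi'(b_{j+1})\,db_{j+1}.
\]
For large $K$ the inequality $|db_j|\le|du_j|/(2R)$ propagates, and it gives $|du_{j+1}|\ge K|du_j|/(4R^2)$. Thus $g(0,n)\ge n-o(1)$ on this event, for fixed $n$ and $R$. As $g\ge0$, it follows that $e_n=1+2\EE w_0-\EE g(0,n)/n\to0$.
\end{proof}

\section{Lines at hyperbolic times}\label{sec:curves}

We show that at a hyperbolic time a short segment is mapped, almost affinely, onto a beam wide enough to meet many scatterers. We also bound the third derivative of the finite-time stable slope along the segment.

\subsection{Distortion and the stable slope}

Fix an absolute constant $\sigma\in(0,1/100)$, small enough for the proof of Lemma~\ref{lem:curve}. For $x\in X$ and a unit vector $v$ put $v_j=DT^j(x)v$ and
\begin{equation}\label{eq:eps}
\eps_j=1+2w_j-\log_K\bigl(|v_{j+1}|/|v_j|\bigr).
\end{equation}
Then $\eps_j\ge w_j$, and $\log_K(|v_{j+1}|/|v_j|)$ differs from $1$ by at most $\eps_j$.

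\begin{definition}
An integer $n\ge1$ is a \textbf{hyperbolic time} for $(x,v)$ if $\sum_{l\le j<n}\eps_j\le\sigma(n-l)$ for all $0\le l<n$; compare \cite{ABV}. Put $\lambda_n(x,v)=|du(v_n)|$. Let $v^\perp$ be the unit vector with $v\wedge v^\perp=1$. The \textbf{slope} $F_n(x,v)$ is defined by $du\bigl(DT^n(x)(v^\perp+F_nv)\bigr)=0$.
\end{definition}

By the lemma of Pliss \cite{Pl}, at most $\sigma^{-1}\sum_{j<N}\eps_j$ of the times $1,\dots,N$ fail to be hyperbolic.

\begin{lemma}\label{lem:curve}
Let $n$ be a hyperbolic time for $(x,v)$ and $\lambda=\lambda_n(x,v)$. Then $K^{-2\sigma}|v_n|\le\lambda\le|v_n|$, and the following hold along the segment $x+sv$, $|s|\le K^{0.7}/\lambda$.
\begin{enumerate}
\item[(i)] For $0\le j<n$, $T^j(x+sv)$ lies in $B(x_j,\rho_j)$, within distance $K^{-0.9(n-j)}\lambda|s|$ of $x_j$.
\item[(ii)] $|du_n/ds|=(1+o(1))\lambda$ and $|db_n/ds|\le K^{-0.9}\lambda$.
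\item[(iii)] $|d^3F_n(x+sv,v)/ds^3|\le K^{-0.9}\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $m=n-j$, and $C$ in an exponent is absolute. We have $W(j,n)\le\sigma m$ and $|v_j|\le K^{-(1-\sigma)m}|v_n|$. Since $\tau_{n-1},\tau_n\le K^\sigma$ and $db(v_n)=db'(v_{n-1})$, we get $|db(v_n)|\le2K^{-1+2\sigma}|v_n|$. As $dy=db+\frac12\tau\,du$, this gives $|v_n|\le K^{2\sigma}\lambda$.

\textbf{Distortion.} Put $\gamma_0(z)=x+zv/\lambda$ and $\gamma_{j+1}=f_j\circ\gamma_j$. Then $|\gamma_j'(0)|\le K^{-(1-3\sigma)m}$ for $j<n$. Consider an interval around $0$, inside $|z|\le K^{0.7}$, on which $|\gamma_j'|\le2K^{-(1-3\sigma)m}$ for all $j<n$. There $|\gamma_j-x_j|\le K^{-0.9m}|z|<\rho_j/2$, so \eqref{eq:der} applies. Put $A_j=Df_j(\gamma_j)$. The equation $\gamma_{j+1}''=A_j\gamma_j''+D^2f_j(\gamma_j',\gamma_j')$ gives, for $j\le n$,
\[
|\gamma_j''|\le\sum_{i<j}K^{j-i+\sigma(n-i)}\cdot4K^{-2(1-3\sigma)(n-i)}\le8K^{-m-(1-7\sigma)(m+1)} .
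\]
After integration over $|z|\le K^{0.7}$ this improves the assumed bound, which therefore holds on the whole interval. This proves (i). The case $m=0$ gives the first half of (ii), and $b_n=b'(\gamma_{n-1})$ gives the second. The same summation bounds $\gamma_j'''$. So for $j<n$ and $1\le k\le3$,
\begin{equation}\label{eq:gk}
|\gamma_j^{(k)}|\le K^{(-k+C\sigma)m},\qquad\|A_j^{(k)}\|\le K^{1+(-k+C\sigma)m}.
\end{equation}

\textbf{The slope.} Let $Y_j(z)$ solve $Y_{j+1}=A_jY_j$ with $du(Y_n)=0$ and $\gamma_j'\wedge Y_j=1$. Then $|Y_n|\le2$, hence $|Y_j|\le2K^{(1+\sigma)m}$. Also $Y_0=\lambda(v^\perp+Fv)$, where $F(z)=F_n(\gamma_0(z),v)$. For $k\ge1$ write $Y_j^{(k)}=\alpha_j^k\gamma_j'+\beta_j^kY_j$. Then $\alpha_n^k=0$ and $\alpha_0^k=\lambda^2F^{(k)}$. Differentiation of the recurrence and of the normalization gives
\[
\alpha_{j+1}^k-\alpha_j^k=\sum_{p=1}^k\binom kp\bigl(A_j^{(p)}Y_j^{(k-p)}\bigr)\wedge Y_{j+1},\qquad
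\beta_j^k=-\sum_{p=1}^k\binom kp\gamma_j^{(p+1)}\wedge Y_j^{(k-p)}.
\]
Let $k\le3$, and assume that $|Y_j^{(i)}|\le K^{(1-i+C\sigma)m}$ for $i<k$ and $j<n$. By \eqref{eq:gk}, $|\alpha_{j+1}^k-\alpha_j^k|\le K^{(2-k+C\sigma)m}$. For $k\le2$ we get $|\alpha_j^k|\le K^{(2-k+C\sigma)m}$ and $|\beta_j^k|\le K^{(-k+C\sigma)m}$, so the assumed bound holds for $i=k$ too. For $k=3$ the increments are summable:
\[
\lambda^2|F'''|\le\sum_{m\ge1}K^{(-1+C\sigma)m}\le K^{-0.9}
\]
if $\sigma$ is small. Since $z=\lambda s$, this is (iii).
\end{proof}

\subsection{Nearby scatterers and porous sets}

For a primitive $\Delta$, let $S_\Delta(M)$ be the arc $|u-u_\Delta|\le M/t_\Delta$. The next lemma is a standard covering argument from Diophantine approximation.

\begin{lemma}\label{lem:lattice}
Fix $a\in(0,\frac14]$ and $M\ge1$. Let $I=[u_0-L,u_0+L]$, where $d(u_0)\ge K^{-\sigma}$ and $K^{1/30}\le L\le K$. For small $r$:
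\begin{enumerate}
\item[(i)] the arcs $S_\Delta(M)$ with $t_\Delta\le a$ that meet $I$ have total length at most $8aML$;
\item[(ii)] at least $a^2L/1300$ primitive vectors satisfy $u_\Delta\in I$ and $a/100\le t_\Delta\le a$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For such an arc, $K^{-\sigma}\le d(u_0)\le t_\Delta^2|u_\Delta-u_0|\le t_\Delta^2L+Mt_\Delta$. Hence $1/t_\Delta=o(L)$, and $S_\Delta(1/(2a))$ lies within distance $2L$ of $u_0$. Nonparallel lattice vectors have $|\Delta\wedge\Delta'|\ge1$, so
\[
|u_\Delta-u_{\Delta'}|\ge\frac1{t_\Delta t_{\Delta'}}\ge\frac1{2at_\Delta}+\frac1{2at_{\Delta'}} .
\]
Opposite vectors are $\pi K$ apart. Thus the arcs $S_\Delta(1/(2a))$ do not overlap, and $\sum1/t_\Delta\le4aL$.

(ii) By Minkowski's theorem, for every $u$ there is a primitive $\Delta$ with $0\le\Delta\cdot\omega_u\le a/(2r)$ and $|\Delta\wedge\omega_u|\le2r/a$. So the arcs $S_\Delta(\pi/a)$ with $t_\Delta\le a$ cover the circle. By (i), those with $t_\Delta\le a/100$ cover a part of $I$ of length less than $L/2$. The others have length at most $200\pi/a^2$, and they cover at least $L/2$ of the middle half of $I$.
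\end{proof}

\begin{corollary}\label{cor:cross}
Fix $a\in(0,\frac14]$. Let $n$ be a hyperbolic time for $(x,v)$ and $\lambda=\lambda_n(x,v)$. Let $\Delta$ be primitive, with $a/100\le t_\Delta\le a$ and $|u_\Delta-u_n(x)|\le K^{1/2}$. Then $T^n$ maps a subsegment of the segment of Lemma~\ref{lem:curve} onto a curve in $X_\Delta$ on which $b'$ runs through $(-1,1)$, and
\begin{equation}\label{eq:cross}
|db'/ds|=(1+o(1))t_\Delta\lambda,\qquad|du/db'|\le C,\qquad|db/db'|=o(1).
\end{equation}
This subsegment contains $x$ if $x_n\in X_\Delta$. At least $cK^{1/20}$ of these subsegments, pairwise disjoint, lie in $|s|\le K^{1/20}/(2\lambda)$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:curve}(ii), the image of the segment is a graph $b=b(u)$ with slope $o(1)$ and $|b|<1$. On $S_\Delta(3)$ the function $b(u)+\varphi_\Delta(u)$ has derivative $(1+o(1))t_\Delta$ and passes through $(-1,1)$. Now use \eqref{eq:square}. For the count, note that $d(u_n(x))\ge\rho_n\ge K^{-\sigma}$, and apply Lemma~\ref{lem:lattice}(ii) with $L=K^{1/20}/4$.
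\end{proof}

Call a subset $\mathcal A$ of a line \textbf{$c$-porous at $(x,R)$} if the points at distance more than $K^{-3/2}R$ from $\mathcal A$ fill at least the fraction $c$ of the open interval $I(x,R)$ of length $R$ centred at $x$. Porosity at many scales makes a set small; compare \cite{KR} and the nested covers of \cite{OA,Sl}.

\begin{lemma}\label{lem:porous}
Suppose that each $x\in\mathcal A$ has lengths $R_1(x),\dots,R_p(x)$ such that $R_{l+1}(x)\le K^{-2}R_l(x)$ and $\mathcal A$ is $c$-porous at every $(x,R_l(x))$. Suppose also that $R_l(x')/R_l(x)\in[\frac12,2]$ whenever $x,x'\in\mathcal A$ and $|x-x'|\le R_l(x)$. Put $V_l=\bigcup_{x\in\mathcal A}I(x,R_l(x))$. Then $|\mathcal A|\le(1-c/2)^{p-1}|V_1|$.
\end{lemma}

\begin{proof}
We have $\mathcal A\subset V_{l+1}\subset V_l$. If $I(x',R_{l+1}(x'))$ meets $I(x,R_l(x))$, then $|x-x'|\le\max\{R_l(x),R_l(x')\}$, so $R_{l+1}(x')\le2K^{-2}R_l(x)$. Hence at least the fraction $c$ of each $I(x,R_l(x))$ lies outside $V_{l+1}$. Every compact subset of $V_l$ is covered by finitely many of these intervals with overlap at most two. Therefore $|V_l\setminus V_{l+1}|\ge\frac c2|V_l|$.
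\end{proof}

We shall apply the lemma on every line of a fixed direction in every chart. By Lemma~\ref{lem:curve}(i), $V_1$ will lie in the chart. Fubini's theorem then bounds the $\mu$-measure of the set in question by $(1-c/2)^{p-1}$.

\section{The probability of a cancellation}\label{sec:cancel}

We derive the relation \eqref{eq:intro3}, deduce porosity from it, and show that a cancellation produces it at many scales.

For $x\in X$ and a unit vector $v$, put $x^*=Jx$ and $v^*=DJ\,v$. A star marks the quantities that belong to $(x^*,v^*)$; they describe the past of $x$. Note that $J(x+sv)=x^*+sv^*$.

\begin{definition}
A pair $(j,k)$ is \textbf{matched} for $(x,v)$ if $j$ is a hyperbolic time for $(x,v)$, $k$ is a hyperbolic time for $(x^*,v^*)$,
\[
w_j,w_k^*\le\sigma,\qquad K^{-0.6}\le\lambda_j/\lambda_k^*\le K^{0.6},
\]
and there is a vector $Z$ with $v\wedge Z=1$ whose images $Z_i=DT^i(x)Z$ satisfy
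\[
|Z_{j+1}|\le K^{-1+\sigma}|Z_j|,\qquad|Z_{-k-1}|\le K^{-1+\sigma}|Z_{-k}|.
\]
\end{definition}

\begin{lemma}\label{lem:matched}
Let $(j,k)$ be matched for $(x,v)$, and put $R=K^{1/20}/\min\{\lambda_j,\lambda_k^*\}$. The set $\mathcal A$ of the $s$ such that $(j,k)$ is matched for $(x+sv,v)$ is $c$-porous at $(0,R)$.
\end{lemma}

\begin{proof}
\textbf{The relation.} Consider any point at which the pair is matched, and write $Z=v^\perp+\zeta v$. At time $j$ we have $db'=db+\tau_j\,du$ and
\[
1=v_j\wedge Z_j=du(v_j)\,db'(Z_j)-db'(v_j)\,du(Z_j).
\]
The numbers $\tau_j,\tau_{j+1}$ lie in $[K^{-\sigma},K^\sigma]$. By Lemma~\ref{lem:curve}(ii), $db'(v_j)=(1+o(1))\tau_j\,du(v_j)$. Moreover $|db'(Z_j)|=|db(Z_{j+1})|\le K^{-1+3\sigma}|Z_j|$, so $db'(Z_j)=o(1)\,\tau_j\,du(Z_j)$. Finally $du(Z_j)=(\zeta-F_j)\,du(v_j)$. Hence
\[
F_j-\zeta=(1+o(1))/(\tau_j\lambda_j^2).
\]
Since $J$ reverses orientation, $-DJ\,Z=(v^*)^\perp-\zeta v^*$. The same computation for this vector gives $F_k^*+\zeta=(1+o(1))/(\tau_k^*\lambda_k^{*2})$. Adding, we obtain
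\begin{equation}\label{eq:relation}
F_j+F_k^*=\frac{1+o(1)}{\tau_j\lambda_j^2}+\frac{1+o(1)}{\tau_k^*\lambda_k^{*2}} .
\end{equation}

By symmetry assume that $\lambda:=\lambda_j(x,v)\le\lambda_k^*(x,v)$. Lemma~\ref{lem:curve} applies on $|s|\le R$ in both directions of time. Let $P$ be the quadratic Taylor polynomial at $s=0$ of $\lambda^2(F_j+F_k^*)$. By Lemma~\ref{lem:curve}(iii), the remainder is at most $\lambda^2K^{-0.9}\lambda_k^*R^3\le K^{-0.15}$. With \eqref{eq:relation} and Lemma~\ref{lem:curve}(ii),
\begin{equation}\label{eq:P}
\frac1{2\tau_j(s)}-1\le P(s)\le\frac2{\tau_j(s)}+\frac2{\tau_k^*(s)}+1\qquad(s\in\mathcal A,\ |s|\le R).
\end{equation}
Let $M$ be a large absolute constant.

\textbf{A large polynomial.} Suppose that $\sup_{|s|\le R}|P|>M$. Then $\{|s|\le R:|P|\le\sqrt M\}$ consists of at most two intervals, of total length at most $CM^{-1/4}R$. At any other point of $\mathcal A\cap[-R,R]$, \eqref{eq:P} gives $\min\{\tau_j,\tau_k^*\}\le5/\sqrt M$. So $u_j$ or $u_k^*$ lies in an arc $S_\Delta(3)$ with $t_\Delta\le10/\sqrt M$. A change of $s$ by $K^{-3/2}R$ moves $u_j$ and $u_k^*$ by less than $1$, so it keeps this coordinate in $S_\Delta(4)$. Apply Lemma~\ref{lem:lattice}(i) with $L=2\lambda R$ and with $L=2\lambda_k^*R$. The values of $s$ obtained in this way have measure at most $CM^{-1/2}R$. For large $M$, $\mathcal A$ is therefore $\frac12$-porous at $(0,R)$.

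\textbf{A bounded polynomial.} Otherwise \eqref{eq:P} gives $\tau_j\ge1/(2M+2)$ on $\mathcal A\cap[-R,R]$. Corollary~\ref{cor:cross} with $a=1/(4M+4)$ provides $cK^{1/20}$ disjoint intervals in $|s|\le R/2$ on which $\tau_j\le a$. They miss $\mathcal A$, and each has length at least $1/\lambda=K^{-1/20}R$.
\end{proof}

\begin{definition}
Given $\delta>0$, an orbit has a \textbf{cancellation} of length $n\ge1$ at time $i$ if $D(i-n,i)$, $D(i,i+n)$ and $g(i-n,i+n)$ are all at most $\delta n$.
\end{definition}

\begin{thm}\label{thm:cancel}
There is $\delta\in(0,1)$ such that, for small $r$, a cancellation of length $n$ at a given time has probability at most $Ce^{-cn}$.
\end{thm}

\begin{proof}
We find matched pairs in long blocks, so that the gain from porosity exceeds the number of ways to place the blocks. Let $B$ be a large integer; $\delta$ will be small in terms of $B$. We may assume that the time is $0$ and that $n$ is large.

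Let $Z$ be the unit vector most contracted by $DT^{-n}(x)$. Then $|Z_{-n}|\le K^{-(1-\delta)n}$ and $|Z_n|\le K^{g(-n,n)}|Z_{-n}|\le K^{-(1-2\delta)n}$. Choose a coordinate vector $v$ with $|v\wedge Z|\ge1/\sqrt2$, and rescale $Z$ so that $v\wedge Z=1$. Then $|v_{\pm n}|\ge1/|Z_{\pm n}|$. With $\eps_j$ as in \eqref{eq:eps}, put
\[
\bar\eps_j=\eps_j+\bigl(1+2w_j-\log_K(|Z_j|/|Z_{j+1}|)\bigr).
\]
Both summands are at least $w_j$, and $\sum_{0\le j<n}\bar\eps_j\le10\delta n$.

Call $j\in[0,n)$ \emph{good} if $\bar\eps$ has average at most $\sigma/(20B)$ on every subinterval of $[0,n)$ containing $j$. By the maximal inequality, at most $CB\delta n$ indices are not good. If $j$ is good and $4B<j<n-4B$, then every $i$ with $|i-j|\le4B$ is a hyperbolic time, and the sum of $\bar\eps_i$ over these $i$ is at most $\sigma/2$.

For $1\le m\le n/(20B)$ let $j_m$ be the first index with $\log_K|v_j|\ge10Bm$. Since $\log_K|v_j|\ge j-10\delta n$, we have $j_m\le0.6n$. A given $j$ equals $j_m$ for at most $2+\eps_{j-1}$ values of $m$. So $j_m$ is good for all but $CB\delta n$ values of $m$. If it is good, then $j_m>4B$ and $\log_K|v_{j_m}|<10Bm+1+\sigma$. Define $k_m$ in the same way from the past. For small $\delta$ we can select $q=\lfloor n/(40B)\rfloor$ values of $m$ for which $j_m$ and $k_m$ are both good.

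After $k_m$ is changed by at most one, $\log_K|v_{j_m}|$ and $\log_K|v^*_{k_m}|$ differ by at most $\frac12+\sigma$. The $Bq$ pairs $(j_m+3i,k_m+3i)$, $0\le i<B$, are then matched. From each pair to the next, $\lambda$ and $\lambda^*$ both grow by a factor of at least $K^2$.

There are at most $2\binom nq^2\le2(CB)^{2q}$ choices of $v$ and of the two increasing lists of indices. For each choice, Lemma~\ref{lem:matched} and Lemma~\ref{lem:curve}(ii) verify the hypotheses of Lemma~\ref{lem:porous}. So the points that lead to this choice have measure at most $(1-c)^{Bq-1}$, with $c$ independent of $B$ and $\delta$. It remains to choose $B$ with $(CB)^2(1-c)^B\le\frac12$.
\end{proof}

\section{Junctions and the product estimate}\label{sec:bridge}

We show that a stretch of small shortfall almost always contains many junctions, and that a junction decouples the two ends of the stretch.

By (H1) and (H2) there are nondegenerate compact intervals $I_0\subset\operatorname{int}I_1$, $I_1\subset(-1,1)$, such that $\chi$ is smooth near $I_1$, $\chi'\ne0$ on $I_1$, and $\int_{I_1}|\chi'|<1$.

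\begin{definition}
A primitive vector $\Delta$ is \textbf{short} if $1/400\le t_\Delta\le1/4$. The flight $x_j$ is a \textbf{junction} if $\Delta_j$ and $\Delta_{j+1}$ are short and $b_{j+1}\in I_0$.
\end{definition}

\begin{lemma}\label{lem:junction}
There is $\beta\in(0,1/100)$ with the following property. Outside a set of measure $Ce^{-cn}$, every $x$ with $h(0,n)\le\beta$ has coordinate vectors $v,v'$ and at least $\beta n$ times $t\in[n/3,\,2n/3-1]$ such that
\begin{equation}\label{eq:usable}
\begin{gathered}
x_t\text{ is a junction},\qquad t\text{ is a hyperbolic time for }(x,v),\\
n-t-1\text{ is a hyperbolic time for }(Jx_n,v').
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We first show that avoiding a junction is a porous condition. Let $t$ be a hyperbolic time for $(x,v)$, and put $R=K^{1/20}/\lambda_t$. Corollary~\ref{cor:cross} with $a=\frac14$ gives $cK^{1/20}$ disjoint intervals in $|s|\le R/2$ on which $\Delta_t$ is short and $b_{t+1}$ runs through $I_0$. On each of them, $u_{t+1}=u_t+K\chi(b_{t+1})$ has derivative comparable to $K\lambda_t$ and sweeps an arc of length comparable to $K$. By \eqref{eq:dio} and Lemma~\ref{lem:lattice}(ii), the middle half of this arc contains $cK$ directions $u_{\Delta}$ of short vectors. When $|u_{t+1}-u_{\Delta}|\le c$ we have $|b_{t+1}+\varphi_\Delta(u_{t+1})|<1$, so $\Delta_{t+1}=\Delta$ by \eqref{eq:square}. We obtain $cK^{21/20}$ disjoint intervals, each of length at least $cK^{-21/20}R$, on which $T^t(x+sv)$ is a junction. The complement of their union is $c$-porous at $(0,R)$.

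Let $\mathcal T$ be a set of positive multiples of $3$. By Lemmas~\ref{lem:curve} and~\ref{lem:porous}, the points $x$ such that every $t\in\mathcal T$ is hyperbolic for $(x,v)$, and no $x_t$ with $t\in\mathcal T$ is a junction, have measure at most $(1-c)^{|\mathcal T|-1}$.

Now let $n$ be large and $h(0,n)\le\beta$. Choose $v$ and $v'$ on which $DT^n(x)$ and $DT^n(Jx_n)$ attain at least half of their norm. The two corresponding sums of \eqref{eq:eps} are at most $\beta n+1$. So the two conditions of hyperbolicity in \eqref{eq:usable} fail for at most $4\beta n/\sigma$ times. Let $\mathcal T$ consist of the multiples of $3$ in $[n/3,2n/3-1]$ that satisfy both conditions and are not junctions. If the conclusion fails, $\mathcal T$ omits at most $5\beta n/\sigma$ of these multiples. The number of such sets $\mathcal T$ grows at an exponential rate that tends to zero with $\beta$. For small $\beta$, a union bound completes the proof.
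\end{proof}

\begin{lemma}\label{lem:jac}
Let $Y_\pm$ be divergence-free vector fields on open subsets of a surface with area form $\Omega$. Let $\kappa_\pm$ be smooth functions without zeros, and let $\psi_\pm$ be the local flows of $V_\pm=Y_\pm/\kappa_\pm$. The map $\Xi(z,s,s')=(\psi_-^sz,\psi_+^{s'}z)$ has absolute Jacobian
\[
|\Omega(V_-,V_+)(z)|\cdot\frac{\kappa_-(z)}{\kappa_-(\psi_-^sz)}\cdot\frac{\kappa_+(z)}{\kappa_+(\psi_+^{s'}z)} .
\]
\end{lemma}

\begin{proof}
The flow $\psi_\pm$ preserves $\kappa_\pm\Omega$. The derivative of $\Xi$ is the linear map $(\xi,s,s')\mapsto(\xi+sV_-,\xi+s'V_+)$ followed by $D\psi_-\times D\psi_+$.
\end{proof}

\begin{thm}\label{thm:bridge}
Let $\Phi,\Psi\colon[0,\infty)\to[0,1]$ be $M$-Lipschitz, and let $1\le m\le n/64$. For small $r$,
\begin{multline*}
\EE\bigl[\Phi(h(0,m))\,\Psi(h(n-m,n))\,\mathbf 1_{\{h(0,n)\le\beta\}}\bigr]\\
\le C\,\EE\Phi(h(0,m))\,\EE\Psi(h(0,m))+C(1+M)e^{-cn}.
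\end{multline*}
\end{thm}

\begin{proof}
We slide a junction along one curve that hardly changes the distant past, and along another that hardly changes the distant future. We may assume that $n$ is large. By Lemma~\ref{lem:junction} and averaging over $t$, it suffices to prove the bound on the set $G$ where $h(0,n)\le\beta$ and \eqref{eq:usable} holds, for fixed $t,v,v'$.

Describe an orbit by its collision $z=(\theta,b)=(u_t/K,b_{t+1})$, so that $\mu=d\theta\,db/(4\pi)$. The constant fields $v$ at $x$ and $v'$ at $Jx_n$ become divergence-free fields $Y_-$ and $Y_+$ in the variable $z$. Put $\kappa_\pm=db(Y_\pm)$ and $V_\pm=Y_\pm/\kappa_\pm$, where $\kappa_\pm\ne0$. Let $z\in G$. By Corollary~\ref{cor:cross}, the integral curves of $V_\pm$ through $z$ extend over $b\in I_1$, and $\kappa_\pm$ is constant on them up to a factor $1+o(1)$. The incoming direction $\theta$ on the first curve, and the outgoing direction $\theta+\chi(b)$ on the second, have $b$-derivative $O(1/K)$. That is,
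\[
V_-=\bigl(O(1/K),\,1\bigr),\qquad V_+=\bigl(-\chi'(b)+O(1/K),\,1\bigr).
\]
Hence the map $\Xi$ of Lemma~\ref{lem:jac} is defined on $G\times[-c,c]^2$ and has Jacobian at least $c$. It is injective. Indeed, its value determines the two integral curves over $I_1$, and these cross only once.

Passing from $z$ to $\psi_-^sz$ moves $x$ along $v$ by at most $C/\lambda_t$. By Lemma~\ref{lem:curve}(i), each $x_j$ with $0\le j\le m$ moves by at most $K^{-n/4}$. We have $W(0,m)\le\beta n$, so $\rho_j\ge K^{-\beta n}$. By \eqref{eq:der}, $DT^m$ changes by at most $mK^{m+\beta n-n/4}$. This matrix has norm at least one, and $\rho$ is $1$-Lipschitz, so $h(0,m)$ changes by at most $CK^{-n/5}$. By reversal, the same holds for $h(n-m,n)$ when $z$ is replaced by $\psi_+^{s'}z$.

Regard $\Phi(h(0,m))$ and $\Psi(h(n-m,n))$ as functions $\tilde\Phi$ and $\tilde\Psi$ of $z$. On $G\times[-c,c]^2$ we have shown that
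\[
\tilde\Phi(z)\tilde\Psi(z)\le\tilde\Phi(\psi_-^sz)\,\tilde\Psi(\psi_+^{s'}z)+CMK^{-n/5}.
\]
Integrate and change variables by $\Xi$.
\end{proof}

\section{A quadratic inequality across scales}\label{sec:scales}

We now prove \eqref{eq:intro4}. The argument uses only stationarity, Lemma~\ref{lem:D}, and Theorems~\ref{thm:cancel} and~\ref{thm:bridge}.

\subsection{Concatenation and intermediate shortfalls}

Let $Q(j)$ be one plus the greatest length of a cancellation at time $j$, with $Q(j)=1$ if there is none. By Theorem~\ref{thm:cancel}, $\PP(Q(j)>n)\le Ce^{-cn}$. The next lemma is the truncation argument of \cite{OA,Sl}, adapted to weights.

\begin{lemma}\label{lem:concat}
There is $C_0\ge1$ such that, for $i\le j\le k$,
\[
D(i,k)\le C_0\bigl(D(i,j)+D(j,k)+Q(j)\bigr).
\]
In particular $e_{2n}\le C(e_n+1/n)$.
\end{lemma}

\begin{proof}
Put $D=D(i,j)+D(j,k)$ and $t=\lfloor(i|k)_j-D\rfloor$. By Lemma~\ref{lem:D}(i), $t\le\min\{j-i,k-j\}$. Suppose that $\delta t\ge3D+4$. Items (iii) and (iv) of that lemma give $(j-t|j+t)_j\ge t-D-2$. Hence
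\[
g(j-t,j+t)\le2t+D-2(t-D-2)\le\delta t .
\]
So there is a cancellation of length $t$ at $j$, and $t<Q(j)$. In either case $(i|k)_j\le C(D+Q(j))$. Apply Lemma~\ref{lem:D}(ii).
\end{proof}

From now on $n_0$ and $N\ge n_0^2$ are powers of two, and sums over scales run over powers of two. We assume that $n_0$ is large and $e_N$ is small, with thresholds independent of $r$. Put $\bar e=e_N+1/n_0$.

\begin{lemma}\label{lem:middle}
Fix $\eta\in(0,\beta/2)$ and a Lipschitz function $\phi\colon[0,\infty)\to[0,1]$ that equals $1$ on $[\eta,\beta/2]$ and vanishes outside $[\eta/2,\beta]$. Put $p_n=\EE\,\phi(h(0,n))^2$. Then $\sum_{\sqrt{n_0}\le n\le N}p_n\le C\bar e$. Here $C$ and the thresholds depend on $\phi$.
\end{lemma}

\begin{proof}
An intermediate shortfall is either spread unevenly, which has summable probability, or is visible at both ends, which is rare. Split $[0,n]$ into $64$ equal intervals with shortfalls $h_1,\dots,h_{64}$. Put $h=h(0,n)$, $H=\exp(-h)$ and $H_i=\exp(-h_i)$. Superadditivity and convexity give $H\le\frac1{64}\sum H_i$. Hence
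\[
\mathcal V_n:=\tfrac1{64}\sum(H_i-H)^2\le\tfrac1{64}\sum H_i^2-H^2 .
\]
The expectations on the right telescope over the scales. Since $1-2e_N\le\EE H^2\le1$ at each scale up to $N$, we get $\sum_{n\le N}\EE\mathcal V_n\le12e_N$.

Put $\Psi(s)=\min\{1,4s/\eta\}$. We claim that
\[
\phi(h)^2\le2\phi(h_1)^2\,\Psi(h_{64})\,\mathbf 1_{\{h\le\beta\}}+C\mathcal V_n .
\]
We may assume that $\eta/2\le h\le\beta$. If $h_{64}<\eta/4$, then $\mathcal V_n\ge c$. Otherwise $\Psi(h_{64})=1$, and the claim holds because $\phi(h)$ is a Lipschitz function of $H$.

By Theorem~\ref{thm:bridge}, $p_n\le Ce_Np_{n/64}+C\EE\mathcal V_n+Ce^{-cn}$. Also $p_n\le Ce_N$ at every scale up to $N$. So the sum $S$ in the statement satisfies $S\le Ce_N(S+Ce_N)+C\bar e$. This proves the lemma, as $e_N$ is small.
\end{proof}

\subsection{Fast stretches between two losses}

Put $\beta'=\beta/(16C_0^2)$. Let $\alpha\le\delta/(600C_0^2)$ be a negative power of two, and put $\epsilon=\min\{\alpha,\beta'/2\}$. A much smaller constant $\eta\le\epsilon$ is fixed in the next proof.

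\begin{definition}
Time $i$ is \textbf{calm} if, for every $n\ge n_0$, both $W(i-n,i+n)$ and $\max_{|j-i|\le n}Q(j)$ are at most $\eta n$. Time $i$ has a \textbf{bridge at scale} $n$ if there is $[j,k]\subset[i-n,i+n]$ with
\[
k-j\ge\epsilon n,\qquad h(j,k)\le\beta',\qquad D(i-n,j)\ge\epsilon n,\qquad D(k,i+n)\ge\epsilon n .
\]
Time $i$ is \textbf{regular} if it is calm, has no bridge at any power of two in $[n_0,2N]$, and satisfies $h(i,i+n_0)\le\beta'$.
\end{definition}

\begin{lemma}\label{lem:regular}
A given time fails to be regular with probability at most $C(e_N^2+e_{n_0}+1/n_0)$.
\end{lemma}

\begin{proof}
We have $\EE w_0\le e_{n_0}$. By the maximal ergodic inequality, the tail bound for $Q$ and Markov's inequality, the first and third conditions fail with probability at most $C(e_{n_0}+1/n_0)$. So let time $0$ be calm, with a bridge $[j,k]$ at scale $n$. We extend the bridge until a loss is visible at each end.

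Let $m$ be the largest power of two not exceeding $\beta'\epsilon n/200$, and $m'$ the largest not exceeding $\beta m/100$. A \emph{cell} is an interval $[p,p+m]\subset[-n,n]$ with $p\in m'\Z$. The number of cells is bounded, independently of $\eta$. For small $\eta$ we have $W(-n,n)\le m'$, so an interval of length $m'$ has $\ell\le3m'$. By Lemma~\ref{lem:D}(ii), the shortfalls of consecutive cells differ by at most $\beta/8$.

The first third of $[j,k]$ contains nonoverlapping cells that cover a quarter of $[j,k]$. One of them has $h\le4\beta'$; let $j'$ be its right endpoint. Starting with this cell, move left to the first cell $I_-$ with $h(I_-)\ge\eta$. The union of the cells passed before it splits into boundedly many pieces, each of deficit less than $\eta m$. By Lemma~\ref{lem:concat} this union has deficit at most $C\eta n$, with $C$ independent of $\eta$. Fix $\eta\le\beta/4$ so small that
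\[
C\eta n<\min\{\epsilon n,m/2\},\qquad 2\eta n\le m'.
\]
Then $I_-$ exists, because $D(-n,j)\ge\epsilon n$. It satisfies $\eta\le h(I_-)\le\beta/2$. The interval from the left end of $I_-$ to $j'$ has deficit at most $m$: it is either $I_-$ itself, or the union above extended by one step of length $m'$.

Construct $k'$ and $I_+$ in the same way from the last third of $[j,k]$. Let $I$ be the smallest interval containing $I_-$ and $I_+$. Then $|I|\ge(k-j)/3\ge64m/\beta'$ and $D(j',k')\le3\beta'|I|$. Two applications of Lemma~\ref{lem:concat} give
\[
D(I)\le C_0^2\bigl(3\beta'|I|+3m\bigr)\le\beta|I|.
\]
Apply Theorem~\ref{thm:bridge}, with $\Phi=\phi^2$ and $\Psi(s)=\min\{1,s/\eta\}$, to each of the boundedly many possible intervals $I$. Time $0$ is calm and has a bridge at scale $n$ with probability at most $Cp_me_N+Ce^{-cn}$. The ratio $m/n$ is constant and $\sqrt{n_0}\le m\le N$. So by Lemma~\ref{lem:middle} the sum over the scales is at most $C\bar e^2$.
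\end{proof}

Call time $0$ \textbf{typical} if, for every $n\ge1$, fewer than $\alpha n$ times in $[-n,n]$ fail to be regular. A typical time is regular. By the maximal ergodic inequality, the bound of Lemma~\ref{lem:regular} also holds for the probability that $0$ is not typical.

\begin{lemma}\label{lem:typical}
Let time $0$ be typical. Then:
\begin{enumerate}
\item[(i)] $D(-n,n)\le\delta n/50$ for every power of two $n\in[n_0/\alpha,N]$;
\item[(ii)] $(-j|k)_0\le4\max\{n_0/\alpha,Q(0)\}$ for all $1\le j,k\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an interval \emph{fast} if $h\le\beta'$ on it. Let $i$ be regular. We claim that, for each power of two $m\in[n_0,N]$, the interval $[i-2m,i+2m]$ contains a fast interval of length $m$. This holds for $m=n_0$. Suppose that $[j,k]$ is such an interval for some $m<N$. There is no bridge at scale $4m$, so one of $[i-4m,j]$ and $[k,i+4m]$ has deficit less than $4\epsilon m$. It contains a fast interval of length $2m$, and the claim follows by induction.

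(i) Put $m=\alpha n$. Every subinterval of $[-n,n]$ of length $m$ contains a regular time. So every subinterval of length $5m$ contains a fast interval of length $m$. Let $p$ be the largest time in $[-n,n]$ with $D(-n,p)<\epsilon n$. If $p+1+5m\le n$, choose a fast interval $[j,k]\subset[p+1,p+1+5m]$ of length $m$. Then $D(-n,j)\ge\epsilon n$, and since $0$ has no bridge at scale $n$, we have $D(k,n)<\epsilon n$. In either case $[-n,n]$ splits into three intervals, of which the outer two have deficit less than $\epsilon n$ and the middle one has length at most $6m$. By Lemma~\ref{lem:concat} and calmness,
\[
D(-n,n)\le C_0^2(2\epsilon+6\alpha+4\eta)n\le\delta n/50 .
\]

(ii) Let $t$ be the least power of two that is at least $\max\{n_0/\alpha,Q(0)\}$. If $j\le t$ or $k\le t$, then $(-j|k)_0\le t+W(-t,t)\le2t$. Otherwise put $t_i=\min\{2^it,k\}$. As long as $t_i<k$, item (i) and Lemma~\ref{lem:D}(iii) give $(t_i|t_{i+1})_0\ge(1-\delta/25)2^it$. Iteration of Lemma~\ref{lem:D}(iv) yields
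\[
(t|k)_0\ge\min_{i\ge0}\bigl\{(1-\delta/25)2^it-i-1\bigr\}=(1-\delta/25)t-1 .
\]
The same bound holds for $(-t|{-j})_0$. If $(-j|k)_0\ge t$, then $(-t|t)_0\ge(1-\delta/25)t-3$, and so $g(-t,t)\le\delta t/10+6\le\delta t$. Together with (i), this is a cancellation of length $t\ge Q(0)$, which is impossible.
\end{proof}

\begin{prop}\label{prop:quad}
If $n_0$ is large and $e_N$ is small, then $e_N\le C\bigl(e_N^2+e_{n_0^2}+1/n_0\bigr)$.
\end{prop}

\begin{proof}
Put $n_1=n_0^2$, and build $[0,N]$ by adjoining intervals of length $n_1$ one at a time. Lemma~\ref{lem:D}(ii) and stationarity give
\[
e_N\le e_{n_1}+\frac2{n_1}\max_{1\le j\le N}\EE\,(-j|n_1)_0 .
\]
If $0$ is typical, use Lemma~\ref{lem:typical}(ii). Otherwise use $(-j|n_1)_0\le n_1+W(0,n_1)$. Thus
\[
\EE\,(-j|n_1)_0\le Cn_0+n_1\PP(0\text{ is not typical})+n_1\EE w_0 .
\]
Since $\EE w_0\le e_{n_0}\le e_{n_1}$, the assertion follows.
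\end{proof}

\section{The ergodic component and the proof of the main results}\label{sec:final}

We first make Lemma~\ref{lem:start} uniform in time. We then prove an approximate zero--one law for invariant sets and deduce the main results.

\begin{prop}\label{prop:uniform}
As $r\to0$, $\sup_je_{2^j}\to0$. Consequently the top Lyapunov exponent $\lambda_+$ of $T$ satisfies $\int\lambda_+\,d\mu=(1+o(1))\log K$.
\end{prop}

\begin{proof}
We use the bootstrap of \cite{Sl}. Given a small $\zeta>0$, take a large power of two $n_0\ge\zeta^{-2}$. By Lemma~\ref{lem:start}, $e_{n_0^2}\le\zeta^2$ for small $r$. Suppose that $N$ is the least power of two with $e_N>\zeta$. Then $N>n_0^2$, and $e_N\le C\zeta$ by Lemma~\ref{lem:concat}. Proposition~\ref{prop:quad} gives $e_N\le C\zeta^2<\zeta$, a contradiction. Finally, $g(0,1)\le1+w_0$ is integrable, so $\int\lambda_+\,d\mu=(1+2\EE w_0-\lim e_N)\log K$ by the subadditive ergodic theorem.
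\end{proof}

\begin{prop}\label{prop:01}
Uniformly over $T$-invariant measurable sets $A$, $\min\{\mu(A),1-\mu(A)\}=o(1)$.
\end{prop}

\begin{proof}
A finite-time version of Hopf's argument shows that $A$ nearly fills or nearly misses most squares $X_\Delta$ with $\Delta$ short. Junctions then connect these squares.

\textbf{Inside a square.} Choose a unit vector $v$ that lies in the stable Oseledets direction only on a null set; this excludes countably many directions. Then $N^{-1}\log|v_N|\to\lambda_+$ almost everywhere, and also in $L^1$, since $|\log_K|v_N||\le N+W(0,N)$. By Proposition~\ref{prop:uniform}, $\lim N^{-1}\EE\sum_{j<N}\eps_j=o(1)$. By the lemma of Pliss, there are arbitrarily large $n$ for which the set
\[
G_n=\{x:\ n\text{ is a hyperbolic time for }(T^{-n}x,v)\text{ and for }(T^{-n}Jx,v)\}
\]
has measure $1-o(1)$.

Let $\Delta$ be short. Identify $X_\Delta$ with $(-1,1)^2$ by $(b,b')$. The measure $\mu$ has constant density there up to a factor $1+o(1)$, and $\mu(X_\Delta)$ is comparable to $1/K$. Let $Y_-$ and $Y_+$ be the images of the field $v$ under $T^n$ and $JT^n$. Apply Lemma~\ref{lem:jac} with $\kappa_-=db'(Y_-)$ and $\kappa_+=db(Y_+)$. By Corollary~\ref{cor:cross}, the integral curves through a point of $G_n$ cross the square, and they are parallel to its two axes up to $o(1)$. So $\Xi$ is injective over $G_n\cap X_\Delta$, its Jacobian for Lebesgue measure is $1+o(1)$, and each flow time ranges over an interval of length $2$.

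For $x\in A\cap G_n$, both components of $\Xi(x,s,s')$ lie in $A$, except on a set of triples whose measure tends to zero as $n\to\infty$, with $r$ and $A$ fixed. To see this for the first component, note that $T^{-n}x$ and $T^{-n}\psi_-^sx$ are within distance $CK^{-0.9n}$. The map $\psi_-^s$ is injective, with Jacobian at least $\frac12$, and $\mathbf 1_A=\mathbf 1_A\circ T^{-n}$. Now approximate $\mathbf 1_A$ in $L^1$ by a continuous function with compact support in $X$. The second component is treated in the same way, using the invariant set $JA$.

Let $a_\Delta=|A\cap X_\Delta|/4$, where $|\cdot|$ is Lebesgue measure on the square. The change of variables gives
\[
\tfrac14|A\cap G_n\cap X_\Delta|\le(1+o(1))a_\Delta^2,
\]
up to an error that vanishes as $n\to\infty$. Summing over short $\Delta$, we get $\sum\mu(X_\Delta)\,a_\Delta(1-a_\Delta)=o(1)$. Label $\Delta$ by an integer nearest to $a_\Delta$. On the union $X^{\rm sh}$ of the short squares, $\mathbf 1_A$ agrees with the label outside a set of measure $o(1)$.

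\textbf{Between squares.} Let $\Delta,\Delta'$ be short, with $\arg\Delta'-\arg\Delta\in\chi(I_0)$. Consider the collisions with $b\in I_1$ whose incoming and outgoing directions are within $c/K$ of $\arg\Delta$ and $\arg\Delta'$. They have measure at least $cK^{-2}$, and by \eqref{eq:square} they join a flight in $X_\Delta$ to a flight in $X_{\Delta'}$. Since $A$ is invariant, only $o(K^2)$ such pairs have different labels.

Divide the circle into a fixed large number of equal arcs $C_i$. For some integer $p$, all differences of angles in $C_{i+p}-C_i$ and in $C_{i+p+1}-C_i$ lie in $\chi(I_0)$. By \eqref{eq:dio} and Lemma~\ref{lem:lattice}(ii), each arc contains the directions of at least $cK$ short vectors, and there are at most $CK$ short vectors in all. Hence all but $o(K)$ of the vectors in an arc carry the same label, and this label is the same for $C_i$, $C_{i+p}$ and $C_{i+p+1}$. It is therefore the same for all arcs. Replacing $A$ by its complement if necessary, we obtain $\mu(A\cap X^{\rm sh})=o(1)$.

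\textbf{The remaining flights.} Fix $n$. By Lemmas~\ref{lem:start} and~\ref{lem:junction}, the orbits that avoid $X^{\rm sh}$ up to time $n$ have measure at most $Ce^{-cn}+o(1)$. By invariance, $\mu(A)\le n\,\mu(A\cap X^{\rm sh})+Ce^{-cn}+o(1)$. Let $r\to0$ and then $n\to\infty$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\chi$ be odd and satisfy {\rm(H1)} and {\rm(H2)}. For every small $r$, the collision map is ergodic on an invariant set $X_*$. As $r\to0$, $\mu(X_*)\to1$, and the Lyapunov exponents on $X_*$ are $\pm(2+o(1))\log(1/r)$.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:01}, every invariant set has measure at most $\zeta$ or at least $1-\zeta$, where $\zeta=o(1)$. For $\zeta<\frac13$ the sets of the first kind are closed under countable unions, so one of them has maximal measure. Its complement $X_*$ has no nontrivial invariant subset. The invariant set $X\setminus X_*$ contributes at most $(\zeta+\EE w_0)\log K$ to $\int\lambda_+\,d\mu$. By Proposition~\ref{prop:uniform}, the constant value of $\lambda_+$ on $X_*$ is $(1+o(1))\log K$.
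\end{proof}

\begin{corollary}\label{cor:flow}
Let $U$ be admissible at the energy $E$, with $\chi'\ne0$ almost everywhere. As $r\to0$, the flow of $H_r$ has an ergodic component that carries the fraction $1-o(1)$ of the Liouville measure on $\{H_r=E\}$. Its top Lyapunov exponent is given by \eqref{eq:intro2}. If $U$ is $C^\infty$ on $(0,\infty)$, so is the entropy of the flow for the normalized Liouville measure.
\end{corollary}

\begin{proof}
Theorem~\ref{thm:main} applies, by Proposition~\ref{prop:H1}. The Liouville measure is $dq\,d\theta$, where $\theta$ is the direction of $p$. Its total mass is $2\pi+O(r^2)$, of which $O(r^2)$ lies over the scatterer. The flux through the section $X$ is $4\pi r\sqrt{2E}\,\mu$.

Bourgain, Golse and Wennberg \cite{BGW} proved that the pairs $(q,\theta)$ with free path longer than $R/r$ have measure at most $C/R$, for $R>1$. Their statement for $\Z^2$ passes to $\Gamma$ by a linear change of variables. The other points on flights in $X\setminus X_*$ have measure at most $CR\,\mu(X\setminus X_*)$. So the suspension of $X_*$ has mass $2\pi-o(1)$, and the mean return time on it is $(1+o(1))/(2r\sqrt{2E})$. Dividing \eqref{eq:intro1} by this time gives the exponent.

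In the smooth case, Pesin's formula \cite{Pe} says that the entropy is the mean of the top exponent. Orbits that stay in one scatterer conserve angular momentum and contribute nothing. The others contribute $(1+o(1))\,2r\sqrt{2E}\int\lambda_+\,d\mu$, which is \eqref{eq:intro2} by Proposition~\ref{prop:uniform}.
\end{proof}

\appendix

\section{The deflection function of a potential}\label{sec:app}

Here we consider a single scatterer of radius one. Conservation of angular momentum shows that scattering preserves $b$, and reflection symmetry shows that $\chi$ is odd.

\begin{prop}\label{prop:H1}
The deflection of an admissible potential satisfies {\rm(H1)}.
\end{prop}

\begin{proof}
Let $t(b)$ be the time spent in the unit disc. The part of the energy surface over the disc has finite Liouville measure, so $\int t(b)\,db<\infty$. Extend the potential from the closed disc to a smooth function with compact support in the plane, changing it near the origin if it exceeds $E$ there. On the energy surface, the flow of this extension up to time $t$ has derivatives of orders $1$ to $4$ bounded by $e^{C(1+t)}$.

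The radial speed at entry and at exit is $\sqrt{2E(1-b^2)}$, and the radius first decreases and then increases. So the radial speed is at least $c\sqrt{1-|b|}$ during an initial and a final time interval of length $c\sqrt{1-|b|}$. Between them the orbit stays at distance at least $c(1-|b|)$ from the rim. The implicit function theorem for the exit time now gives (H1), with $\Lambda(b)=e^{C(1+t(b))}(1-|b|)^{-C}$.
\end{proof}

\begin{prop}\label{prop:analytic}
Let $U$ be admissible, real-analytic on $(0,1)$ and not identically zero, with $U'(1^-)<2E$. Then {\rm(H2)} holds.
\end{prop}

\begin{proof}
Put $G(s)=s^2(1-U(s)/E)$. For $0<b<1$, the turning point $s(b)$ is the largest root of $G=b^2$. We have $\chi=\pm(\pi-\Theta)$, where
\[
\Theta(b)=2b\int_{s(b)}^\infty\frac{ds}{s\sqrt{G(s)-b^2}} .
\]
Call $b$ degenerate if $G'(s(b))=0$. By analyticity, degenerate values do not accumulate inside $(0,1)$, and $\Theta$ is analytic away from them. By Fatou's lemma, $\Theta$ tends to infinity on both sides of a degenerate value. So if one exists, $\Theta$ is nonconstant on every complementary interval, and (H2) follows.

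Otherwise $\Theta$ is analytic on $(0,1)$, and we must show that it is not constant. Since $G'(1^-)>0$, for $b$ near $1$ the substitution $t=G(s)$ gives
\[
\Theta(b)-\pi=2b\int_{b^2}^1\frac{k(t)\,dt}{\sqrt{t-b^2}},\qquad k(t)=\frac d{dt}\log\frac{G^{-1}(t)}{\sqrt t}.
\]
This tends to zero as $b\to1$. If $\Theta$ were constant, the injectivity of the Abel transform would give $k=0$ near $1$. Then $U$ would vanish near $1$, and hence identically.
\end{proof}

\end{document}
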